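\documentclass[11pt, reqno]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rad}{Rad}
\newcommand{\Bord}{{\sf Bord}}
\newcommand{\BSO}{BSO}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{Tannaka-Krein reconstruction for smooth manifolds}
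\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A topological field theory is a fiber functor on a bordism category. We determine how much of a closed simply connected manifold of dimension $n \geq 5$ can be recovered from these fiber functors. Unitary theories determine a simply connected rational homology sphere up to diffeomorphism when $n \not\equiv 3 \bmod 4$. When $n \equiv 3 \bmod 4$ they determine it exactly up to connected sum with a sphere bounding a parallelizable manifold. If the theories may depend on a background map to the underlying homotopy type, the same holds for every simply connected manifold.

As a consequence, unitary field theories detect every exotic sphere, including the Kervaire spheres, apart from those which Gripaios and Randal-Williams showed that no field theory detects.
\end{abstract}

\section{Introduction}

Tannaka-Krein duality recovers a group from a tensor category and a fiber functor. Green \cite{Green} categorified it to a correspondence between Hopf categories and fusion 2-categories with a fiber functor, and outlined a version at every categorical height. The reason to want these structures, going back to Crane and Frenkel \cite{CF}, is to build topological quantum field theories (TQFTs) which are sensitive to smooth structure.

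In dimension four, semisimple input does not achieve this. Finite semisimple Hopf categories are group-theoretical \cite{DY}, and semisimple oriented TQFTs do not distinguish homeomorphic closed 4-manifolds \cite{Reutter}. This leaves the question at all greater heights: how much of a smooth manifold can semisimple field theories see? The test case was posed by Reutter and Schommer-Pries \cite[Question 1.3]{RSP}, who asked whether they detect exotic spheres.

We answer the test case completely, as part of a reconstruction theorem for simply connected manifolds. To state it, fix a space $X$. An \emph{$X$-manifold} is an oriented manifold with a map to $X$. A \emph{field theory over $X$} is a symmetric monoidal functor from the bordism category $\Bord_n(X)$ of $X$-manifolds to vector spaces \cite{Turaev}. For $X$ a point this is a TQFT in the sense of Atiyah \cite{Atiyah}. A theory is \emph{unitary} if it takes values in Hilbert spaces and sends reversed bordisms to adjoint maps.

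Let $\Theta_n$ be the group of homotopy $n$-spheres and $bP_{n+1}$ the subgroup of those bounding parallelizable manifolds \cite{KM}. Put
\[
\Theta_n^0 = \begin{cases} bP_{n+1} & n \equiv 3 \bmod 4, \\ 0 & \text{otherwise.} \end{cases}
\]
The following is proved as Theorem \ref{Main}.

\begin{thm*}
Let $n \geq 5$, let $X$ be a simply connected CW complex of finite type, and let $M$ and $M'$ be closed simply connected $n$-dimensional $X$-manifolds. Suppose that $\pi_i(X,M)$ is finite for $i \leq n$. The following are equivalent.
\begin{enumerate}
\item $Z(M) = Z(M')$ for every unitary field theory $Z$ over $X$.
\item $Z(M) = Z(M')$ for every field theory $Z$ over $X$, with any ground field.
\item For some $\Sigma \in \Theta_n^0$ there is an orientation preserving diffeomorphism $M' \# \Sigma \to M$ commuting up to homotopy with the maps to $X$.
\end{enumerate}
\end{thm*}

The new implication is $1 \Rightarrow 3$. The implication $3 \Rightarrow 2$ follows from \cite{GRW}. Three choices of $X$ show the scope of the theorem.
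\begin{itemize}
\item For $X$ a point, the hypothesis says that $M$ is a rational homology sphere. So ordinary unitary TQFTs classify simply connected rational homology spheres up to $\Theta_n^0$. In particular, an exotic sphere is detected if and only if it does not lie in $\Theta_n^0$. For example, all eight homotopy 9-spheres are distinguished from one another.
\item For $X = M$ the hypothesis always holds. So for every closed simply connected $M$, unitary theories over $M$ separate the smooth structure set of surgery theory exactly up to the action of $\Theta_n^0$.
\item For $X = \bbC P^\infty$, unitary theories with a background circle bundle classify the homotopy complex projective spaces, each taken with a generator of $H^2$.
\end{itemize}

Section \ref{Procedure} outlines the argument. Section \ref{Theories} reconstructs field theories from numerical invariants, and Section \ref{Manifolds} uses them to reconstruct manifolds. Two calculations are deferred to the appendix.

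\subsection{Prior work, semisimplicity, and state sums}

The study of what unitary theories detect began with \cite{FKNSWW}. Kreck and Teichner \cite{KT} showed that they distinguish simply connected 5-manifolds. Unitary theories are semisimple, by the argument of \cite[Theorem 2.9]{Reutter}.

The closest earlier work is \cite{RSP}. There it is shown that in even dimensions semisimple theories detect exactly stable diffeomorphism, under a finiteness hypothesis on the tangential type. It is also shown that theories valued in super vector spaces detect the exotic spheres which bound no spin manifold. These exist only in dimensions $8k+1$ and $8k+2$. In the other direction, Gripaios and Randal-Williams \cite{GRW} proved that no TQFT detects $bP_{4k}$, and Novey \cite{Novey} found further pairs of highly connected manifolds which ordinary TQFTs do not distinguish.

We take from \cite{RSP} the idea of summing over tangential structures, using the finite path integrals of \cite{Quinn, FHLT}. Two obstacles remain. First, the structures which surgery theory requires, such as framings, form spaces with infinite homotopy groups, and so cannot be summed over. We replace them with a tower of finite approximations. Second, the Kervaire sphere bounds a framed manifold, so no sum of bordism invariants sees it. We detect it with a Gauss sum on a bounding manifold, built from the quadratic function of Brown \cite{Brown}. This construction is modeled on the description of Reshetikhin-Turaev theory as a boundary of Crane-Yetter theory.

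Recovering a theory from a reflection positive invariant is a known idea. It appears for graphs in \cite{FLS}, and the decomposition into multiplicative invariants appears in \cite{MM}. The use of the Doplicher-Roberts theorem for this purpose has been advocated in physics, by McNamara among others. We include proofs in Section \ref{Positive} but claim no novelty for that subsection. Johnson-Freyd and Reutter have described in lectures a relation between surgery theory and their universal target for higher fiber functors. We do not use it.

Our theories are not extended to higher codimension, and we do not construct fusion $n$-categories which produce them. In fact, those which detect exotic spheres cannot be state sums on triangulations in the manner of \cite{DR18}. Such a state sum is a PL invariant, and all homotopy spheres of a given dimension $n \geq 5$ are PL homeomorphic.

\subsection{The Reconstruction Procedure} \label{Procedure}

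Call $M$ and $M'$ \emph{indistinguishable} if condition 1 of the theorem holds. The proof has the following steps.
\begin{enumerate}
\item Use Tannakian reconstruction to show that $M - M'$ is a null vector for every reflection positive invariant of bounded growth.
\item Show that reflection positivity survives summation over any tangential structure with finite fiber.
\item Approximate the normal type $B$ of $M$ by structures $B_j$ with finite fiber, closely enough to recover the bordism theory of $B$.
\item Apply steps 1 and 2 to the indicator function of nullbordant manifolds. This gives a normal bordism from $M$ to $M'$, so that $M' \# \Sigma \cong M$ with $\Sigma \in bP_{n+1}$.
\item When $n \equiv 1 \bmod 4$, apply steps 1 and 2 to a Gauss sum whose sign is the surgery obstruction of the normal bordism.
\end{enumerate}
The outside results used are the Doplicher-Roberts theorem, simply connected surgery, Brown's theorem on quadratic functions, and \cite[Theorem 1]{GRW}. Each is stated where it is needed.

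\subsection{Notation and Conventions}

\begin{itemize}
\item Manifolds are smooth, compact and oriented, and may be empty or disconnected. Morphisms of $\Bord_n(X)$ are taken up to diffeomorphism and homotopy relative to the boundary.
\item We write $\cong_X$ for orientation preserving diffeomorphism compatible up to homotopy with the maps to $X$. For $\Sigma \in \Theta_n$, the collapse map $M \# \Sigma \to M$ makes $M \# \Sigma$ an $X$-manifold.
\item Given $\theta \colon B \to X \times \BSO$, a \emph{$B$-structure} on an $X$-manifold $A$ is a lift, up to a specified homotopy, of its map to $X$ and its stable normal bundle $\nu_A$. The space of these is $\cL_B(A)$. The bordism groups are $\Omega_i(B) = \pi_i(MB)$, where $MB$ is the Thom spectrum.
\item $-A$ is the far end of $A \times [0,1]$. Structures on $A$ and on $-A$ correspond, compatibly with restriction to the boundary.
\item A \emph{filling} of a closed $B$-manifold $Y$ is a $B$-manifold with boundary $Y$. For fillings $A, A', A''$, the pair of pants bordism gives
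\begin{equation} \label{Pants}
[A \cup_Y -A'] + [A' \cup_Y -A''] = [A \cup_Y -A''].
\end{equation}
\item A space is \emph{$\pi$-finite} if it has finitely many components, each with finite homotopy groups of which only finitely many are nonzero. For such a space $S$ and a function $F$ on $\pi_0 S$ with values in a complex vector space, put
\[
\int_S F = \sum_{s \in \pi_0 S} F(s) \prod_{i \geq 1} |\pi_i(S,s)|^{(-1)^i}.
\]
By the long exact sequence of a fibration, an integral over a total space may be computed by integrating first over the fibers.
\item We call $B$ \emph{finite} if the homotopy fiber of $\theta$ is $\pi$-finite. In that case each $\cL_B(A)$ is $\pi$-finite, by obstruction theory.
\end{itemize}

\section{Reconstruction for field theories} \label{Theories}

\subsection{Positive invariants and fiber functors} \label{Positive}

\begin{defn}
Let $w$ be a complex valued function on closed $n$-dimensional $B$-manifolds, invariant under diffeomorphism and under homotopy of the structure.
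\begin{itemize}
\item $w$ is \emph{positive} if, for each closed $(n-1)$-dimensional $B$-manifold $Y$, including $Y = \emptyset$, the formula $\langle A, A' \rangle_w = w(A \cup_Y -A')$ defines a positive semidefinite Hermitian form on the linear span of the fillings of $Y$.
\item $w$ is \emph{tempered} if $|w| \leq b$ for a diffeomorphism invariant $b$ of the underlying $X$-manifold with $b(T \sqcup T') = b(T)b(T')$ and $b(-T) = b(T)$.
\end{itemize}
Invariants of $X$-manifolds are the case $B = X \times \BSO$.
\end{defn}

We use the Doplicher-Roberts theorem in the following form \cite{DR89, Muger}. Let $\cC$ be a small $\bbC$-linear symmetric monoidal dagger category with duals, direct sums and split projections. Assume that its Hom spaces are finite dimensional, that $\End(1) = \bbC$, and that $f^\dagger f = 0$ implies $f = 0$. Then $\cC$ is equivalent to the category of finite dimensional unitary representations of a compact group, with symmetry twisted by a central element $z$ of square one. An irreducible representation on which $z = -1$ has negative categorical dimension. So if all nonzero objects have positive categorical dimension, then $\cC$ has a symmetric monoidal dagger functor to Hilbert spaces.

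\begin{prop} \label{Multiplicative}
Let $\alpha$ be a positive invariant of $X$-manifolds with $\alpha(\emptyset) = 1$ and $\alpha(T \sqcup T') = \alpha(T)\alpha(T')$. Then $\alpha$ is the partition function of a unitary field theory over $X$.
\end{prop}
\begin{proof}
The linearization of $\Bord_n(X)$ is a symmetric monoidal dagger category with duals. The categorical trace of a bordism from $Y$ to itself is the closed manifold obtained by gluing its ends. Write $\tr$ for the value of $\alpha$ on this trace. Morphisms $f, f' \colon Y \to Y'$ are combinations of fillings of $-Y \sqcup Y'$, and $\tr(f'^\dagger f) = \langle f, f' \rangle_\alpha$.

By the Cauchy-Schwarz inequality, $\tr(f^\dagger f) = 0$ exactly when $\tr(hf) = 0$ for all $h$. These negligible morphisms form a tensor ideal closed under $\dagger$. In the quotient, $\tr$ is faithful and positive. Also $\End(\emptyset) = \bbC$, because $T - \alpha(T) \emptyset$ is negligible for each closed $T$.

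Let $v_1, \dots, v_m \colon \emptyset \to Y$ be orthonormal. Then $p = \sum v_i v_i^\dagger$ is a projection of trace $m$, and $\tr(1-p) \geq 0$. Hence $m \leq \alpha(S^1 \times Y)$. By duality, all Hom spaces of the quotient are finite dimensional.

Now add direct sums and split projections. The image of a nonzero projection $p$ has categorical dimension $\tr(p^\dagger p) > 0$. The Doplicher-Roberts theorem gives a functor to Hilbert spaces, and its composite with the functor from $\Bord_n(X)$ is the required theory.
\end{proof}

\begin{prop} \label{Null}
Let $I$ be a positive tempered invariant of $X$-manifolds. If $M$ and $M'$ are indistinguishable, then $\langle M - M', M - M' \rangle_I = 0$.
\end{prop}
\begin{proof}
Let $\cA$ be the span of the closed $n$-dimensional $X$-manifolds. It is a commutative $*$-algebra under disjoint union, with $T^* = -T$, and $\langle a, a' \rangle_I = I(a a'^*)$.

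We claim that multiplication by a closed manifold $T$ is bounded for this form. Fix $a \in \cA$, and put $\omega(x) = I(aa^*x)$ and $s = TT^*$. The functional $\omega$ is positive, so $\omega(s^r)^2 \leq \omega(1)\omega(s^{2r})$. Since $I$ is tempered, $\omega(s^r) \leq C\, b(T)^{2r}$ with $C$ independent of $r$. Iterating the first inequality gives
\[
\omega(s) \leq \omega(1)^{1 - 2^{-k}} C^{2^{-k}} b(T)^2
\]
for all $k$. Thus $\|Ta\| \leq b(T)\|a\|$.

So $\cA$ generates a commutative $C^*$-algebra of operators on the Hilbert space obtained from $\cA$. Let $\alpha$ be a character of this algebra. If $v$ is a combination of fillings of some $Y$, write $[v,v] \in \cA$ for the result of gluing $v$ to its conjugate reflection. For $a \in \cA$ we have $\langle [v,v]a, a \rangle_I = \langle av, av \rangle_I \geq 0$. Hence $[v,v]$ acts as a positive operator, and $\alpha([v,v]) \geq 0$.

By Proposition \ref{Multiplicative}, $\alpha$ is the partition function of a unitary theory, so $\alpha(M - M') = 0$. This holds for every character. Therefore $M - M'$ acts as zero, and we apply it to the unit of $\cA$.
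\end{proof}

\subsection{Summing over structures}

The next statement is the only property of indistinguishable manifolds that we use.

\begin{prop} \label{Sum}
Let $B$ be finite and let $w$ be a positive tempered invariant of $B$-manifolds. If $M$ and $M'$ are indistinguishable, then for every closed $n$-dimensional $B$-manifold $T$,
\begin{equation} \label{Key}
\int_{f \in \cL_B(M)} w\big((M,f) \sqcup -T\big) = \int_{f' \in \cL_B(M')} w\big((M',f') \sqcup -T\big).
\end{equation}
\end{prop}
\begin{proof}
Define an invariant of closed $X$-manifolds by $I(N) = \int_{f \in \cL_B(N)} w(N,f)$. It is tempered, because $\int_{\cL_B(N)} 1$ is multiplicative in $N$.

Let $A$ and $A'$ be fillings of an $X$-manifold $Y$. Then $\cL_B(A \cup_Y -A')$ is the homotopy fiber product of $\cL_B(A)$ and $\cL_B(A')$ over $\cL_B(Y)$. For $s \in \cL_B(Y)$ put $A_s = \int_f (A,f)$, where the integral is over the homotopy fiber of $\cL_B(A)$ at $s$. This is a finite combination of fillings of $(Y,s)$. Integrating first over fibers gives
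\[
\langle A, A' \rangle_I = \int_{s \in \cL_B(Y)} \langle A_s, A'_s \rangle_w,
\]
so $I$ is positive.

Take $Y = \emptyset$. By Proposition \ref{Null}, the vector $\int_f (M,f) - \int_{f'} (M',f')$ is null for $\langle -, - \rangle_w$. By the Cauchy-Schwarz inequality it is orthogonal to $T$.
\end{proof}

\begin{cor} \label{Consequences}
Let $M$ and $M'$ be indistinguishable.
\begin{enumerate}
\item For each prime $p$, they have the same Betti numbers over $\bbF_p$.
\item If $B$ is finite, each $B$-structure on $M$ is bordant to a $B$-structure on $M'$.
\end{enumerate}
\end{cor}
\begin{proof}
For the first claim take $B = X \times \BSO \times K(\bbF_p, i)$, $w = 1$ and $T = \emptyset$. The left side of \eqref{Key} is $\prod_{a \leq i} |H^a(M; \bbF_p)|^{(-1)^{i-a}}$, and we induct on $i$.

For the second, let $w$ be $1$ on nullbordant $B$-manifolds and $0$ on all others. By \eqref{Pants}, $\langle A, A' \rangle_w$ is the indicator function of an equivalence relation, so $w$ is positive. Take for $T$ the manifold $M$ with the given structure. The left side of \eqref{Key} is strictly positive, so some term on the right is nonzero.
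\end{proof}

\section{Reconstruction for manifolds} \label{Manifolds}

Throughout this section, $X$, $M$ and $M'$ are as in the theorem of the introduction. Until Section \ref{Conclusion} we assume that $M$ and $M'$ are indistinguishable.

\subsection{Finite approximations to the normal type}

\begin{construction} \label{Tower}
Factor the given map as $M \to P \to X$, where $M \to P$ is $n$-connected and the fiber of $P \to X$ has no homotopy above degree $n-1$. By hypothesis this fiber is $\pi$-finite. The space $P$ is simply connected and of finite type.

Let $\tau \colon \BSO \to Q$ be the Postnikov truncation which keeps the homotopy groups in degrees at most $n-1$. Whitney sum makes $Q$ a simply connected infinite loop space. By obstruction theory, $\tau \nu_M$ extends to a map $\xi \colon P \to Q$. Put
\[
d \colon P \times \BSO \to Q, \qquad d(x,\beta) = \tau(\beta) - \xi(x).
\]
From now on, $B$ denotes the homotopy fiber of $d$. It maps to $X \times \BSO$, and $M$ has a tautological $B$-structure $f_0$. The fiber of $B \to P$ is the $(n-1)$-connected cover $\BSO\langle n \rangle$. It follows that $f_0$ is an isomorphism on $\pi_i$ for $i \leq n-1$, so that
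\begin{equation} \label{Connectivity}
\pi_i(B,M) = 0 \quad \text{for } i \leq n-1.
\end{equation}

The structure $B$ is not finite. For $j \geq 1$ let $B_j$ be the homotopy pullback of $d$ along the composite
\[
Q \xrightarrow{\ j\ } Q \xrightarrow{j-1} \cdots \xrightarrow{\ 2\ } Q
\]
of multiplication maps. A point of $B_j$ is thus a point of $P \times \BSO$, a point $z \in Q$, and a path from the value of $d$ to $j!\,z$. We obtain a tower
\[
B \to \cdots \to B_{j+1} \to B_j \to \cdots \to B_1 = P \times \BSO
\]
and fiber sequences $B \to B_j \xrightarrow{z} Q$. The map $B_{j+1} \to B_j$ is the identity on the fiber $B$ and covers multiplication by $j+1$. Multiplication by $j!$ on $Q$ has $\pi$-finite fiber, so every $B_j$ is finite.
\end{construction}

\begin{lem} \label{Approximation}
The tower has the following properties.
\begin{enumerate}
\item A class in $H^*(B_1; \bbF_2)$ which vanishes on $B$ vanishes on $B_j$ for large $j$.
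\item The map $\Omega_n(B) \to \Omega_n(B_j)$ is injective for large $j$.
\item For $j$ as in 2, a homomorphism from $\Omega_{n+1}(B_j)$ to a finite abelian group which is trivial on $\Omega_{n+1}(B)$ is trivial on $\Omega_{n+1}(B_{j'})$ for large $j'$.
\item Fix $j$ and a closed $X$-manifold $T$. For large $j'$, the $B_j$-structure induced by any $B_{j'}$-structure on $T$ is also induced by a $B$-structure.
\end{enumerate}
\end{lem}

The proof is in Appendix \ref{TowerAppendix}.

\subsection{Normal bordisms}

We recall simply connected surgery \cite{KM, BrowderBook}. Let $W \to M \times [0,1]$ be a degree one normal map which is a homotopy equivalence on the boundary. It has an obstruction in $L_{n+1}(\bbZ)$, and this group is $\bbZ, 0, \bbZ/2, 0$ for $n+1 \equiv 0,1,2,3 \bmod 4$. If the obstruction vanishes, then $W$ is normally bordant relative to its boundary to an $h$-cobordism.

The obstruction can always be cancelled by passing to a boundary connected sum $W \natural E$, where $E$ is a framed manifold bounded by a homotopy sphere. For $n$ even, $E$ can be taken to be a disk. For $n \equiv 1 \bmod 4$, it can be taken to be a disk or the Kervaire plumbing $E_K$. The boundary $\Sigma_K$ of $E_K$ has order at most two.

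\begin{lem} \label{Surgery}
Let $M''$ be $M$ or $M'$, and let $W$ be a $B$-bordism from $(M,f_0)$ to $M''$ with any $B$-structure. For some $E$ as above, attached along $M''$, the manifold $W \natural E$ is $B$-bordant relative to its boundary to an $h$-cobordism. Moreover $M'' \# \partial E \cong_X M$.
\end{lem}
\begin{proof}
Since $B$ is simply connected, surgeries in the interior make $W$ connected and simply connected \cite[\S3]{Kreck}. Then for any coefficients,
\[
H^i(W,M) \cong H_{n+1-i}(W,M'') = 0 \quad \text{for } i \geq n.
\]
Together with \eqref{Connectivity}, this shows that all the groups $H^i(W,M; \pi_i(B,M))$ vanish. So the structure map $W \to B$ is homotopic relative to $M$ to $f_0 \rho$, for a retraction $\rho \colon W \to M$. In particular $\nu_W \cong \rho^* \nu_M$. We obtain a degree one normal map $W \to M \times [0,1]$, along which the $B$-structure of $W$ is pulled back.

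The restriction $M'' \to M$ has degree one, so it is injective on cohomology with coefficients in each $\bbF_p$. By Corollary \ref{Consequences} it is bijective on these groups. Both manifolds are simply connected, so it is a homotopy equivalence.

Surgery now gives the first claim, since a normal bordism over $M \times [0,1]$ is in particular a $B$-bordism. By the $h$-cobordism theorem the resulting bordism is a cylinder. It carries a map to $X$ extending those on its ends, which gives the second claim.
\end{proof}

\begin{prop} \label{UpTobP}
There is $\Sigma \in bP_{n+1}$ with $M' \# \Sigma \cong_X M$. It may be taken to be $S^n$ if $n$ is even, and to be $S^n$ or $\Sigma_K$ if $n \equiv 1 \bmod 4$.
\end{prop}
\begin{proof}
Choose $j$ as in part 2 of Lemma \ref{Approximation}, and then $j'$ as in part 4 for $T = M'$. By Corollary \ref{Consequences}, some $B_{j'}$-structure on $M'$ is bordant to $(M,f_0)$. The induced $B_j$-structure comes from a $B$-structure $f'$. The classes of $(M,f_0)$ and $(M',f')$ agree in $\Omega_n(B_j)$, hence in $\Omega_n(B)$. Apply Lemma \ref{Surgery}.
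\end{proof}

\subsection{Gauss sums and the Kervaire sphere}

In this subsection $n \equiv 1 \bmod 4$. Write $n + 1 = 2\mu$, so that $\mu \geq 3$ is odd. Cohomology has coefficients in $\bbF_2$. We put $K = K(\bbF_2, \mu)$ and $e(t) = \exp(2\pi i t)$.

A $2\mu$-dimensional $B_j$-manifold $W$ and a class $y \in H^\mu(W, \partial W)$ determine an element $[W,y]$ of $\pi_{2\mu}(MB_j \wedge K)$, the bordism group of the pair $(K,*)$. Brown \cite[\S1]{Brown} proved the following. Suppose that the Wu class $v_{\mu+1}$ vanishes on $B_j$. Then the generator of $\pi^s_{2\mu}(K) = \bbZ/2$ has nonzero image $\lambda$ in this bordism group, and
\begin{equation} \label{BrownFormula}
[W, x+y] = [W,x] + [W,y] + \langle xy, [W] \rangle \lambda.
\end{equation}
The formula for manifolds with boundary follows from the closed case, by extending classes by zero to the double. If $W$ is framed, then $y \mapsto [W,y] \in \{0, \lambda\}$ is the Kervaire form \cite{Browder, Brown}. For $E_K$ this form is nondegenerate and has Arf invariant one.

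\begin{construction} \label{GaussConstruction}
The class $v_{\mu+1}$ vanishes on $M$ because $2(\mu+1) > n$. Since $\mu + 1 \leq n-1$, it vanishes on $B$ by \eqref{Connectivity}. By Lemma \ref{Approximation} we may fix $j_0$ such that it vanishes on $B_{j_0}$, and such that part 2 of that lemma holds for all $j \geq j_0$. Choose a homomorphism
\[
h \colon \pi_{2\mu}(MB_{j_0} \wedge K) \to \bbR/\bbZ, \qquad h(\lambda) = \tfrac12,
\]
and put $\varphi(y) = h[W,y]$. By \eqref{BrownFormula}, $\varphi(x+y) = \varphi(x) + \varphi(y) + \frac12 \langle xy, [W] \rangle$. Taking $x = y$ shows that $4\varphi = 0$.

We normalize $h$ as follows. On the cylinder $W = (M,f_0) \times [0,1]$, cup products of relative classes vanish, so $\varphi$ is additive. By duality, $\varphi(y) = \frac12 \langle yc, [W] \rangle$ for some $c \in H^\mu(M) = H^\mu(P)$. Pulling $c$ back from $P$, the same formula defines a homomorphism on $\pi_{2\mu}(MB_{j_0} \wedge K)$ which kills $\lambda$. We subtract it from $h$. Then $\varphi = 0$ on this cylinder.

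For a $2\mu$-dimensional $B_{j_0}$-manifold $W$, define
\[
G(W) = 2^{\chi(W)/2} \int_{y \in \Map_*(W/\partial W, K)} e(\varphi(y)).
\]
This is a positive multiple of the Gauss sum of $\varphi$ over $H^\mu(W, \partial W)$. Through the maps of the tower, $G$ is also defined for $B$-manifolds and for $B_j$-manifolds with $j \geq j_0$.
\end{construction}

For a closed $n$-manifold $T$, put $\kappa(T) = \sum_{i < \mu} (-1)^i \dim H^i(T)$.

\begin{lem} \label{GaussProperties}
Either $G(W) = 0$, or $G(W)$ is $2^{\kappa(\partial W)/2}$ times an eighth root of unity. The second case holds if $W$ is closed. The function $G$ is multiplicative under disjoint union and invariant under bordism relative to the boundary.
\end{lem}

The proof is in Appendix \ref{GaussAppendix}. In particular, $G$ is a homomorphism from $\Omega_{n+1}(B_j)$ to the eighth roots of unity. When this homomorphism is trivial, $G$ descends to the boundary.

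\begin{prop} \label{GaussPositive}
Let $j \geq j_0$, and suppose that $G = 1$ on closed $B_j$-manifolds. For a closed $n$-dimensional $B_j$-manifold $T$, put $w_j(T) = G(W)$ if $T = \partial W$, and $w_j(T) = 0$ if $T$ is not nullbordant. Then $w_j$ is well defined, tempered and positive.
\end{prop}
\begin{proof}
If $W$ and $W'$ both have boundary $T$, then $W$ is bordant relative to $T$ to $W' \sqcup (W \cup_T -W')$. So $G(W) = G(W')$ by Lemma \ref{GaussProperties}. The same lemma gives $|w_j| \leq 2^{\kappa/2}$, so $w_j$ is tempered.

Fix a closed $(n-1)$-dimensional $B_j$-manifold $Y$. Fillings of $Y$ which are not bordant relative to $Y$ are orthogonal. It is therefore enough to prove positivity on one bordism class of fillings. Choose a representative $U$ of the class. For each $A$ in the class, choose a $B_j$-manifold $W_A$ with boundary $A \cup_Y -U$. Then
\[
W = W_A \cup_U -W_{A'}
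\]
has boundary $A \cup_Y -A'$, so $\langle A, A' \rangle_{w_j} = G(W)$. We show that each ingredient of $G(W)$ splits along $U$.

The Euler characteristic is $\chi(W) = \chi(W_A) + \chi(W_{A'}) - \chi(U)$.

The space $\Map_*(W/\partial W, K)$ is the fiber product of $\Map_*(W_A/A, K)$ and $\Map_*(W_{A'}/A', K)$ over $S = \Map_*(U/Y, K)$, and both restriction maps are fibrations. Choose a point $u$ in each component of $S$. Write $\cF_A(u)$ for the fiber of $\Map_*(W_A/A, K)$ over $u$.

For each $u$ over which some such fiber is nonempty, fix a filling $A_0$ and a point $y_0 \in \cF_{A_0}(u)$. For $y \in \cF_A(u)$, let $\psi(y)$ be the value of $\varphi$ on the class obtained by gluing $y$ and $y_0$ on $W_A \cup_U -W_{A_0}$. The identity \eqref{Pants} holds for gluing along $U$ in the bordism group of $(K,*)$, since the remaining boundary maps to the base point. Hence the value of $\varphi$ on the class glued from $y \in \cF_A(u)$ and $y' \in \cF_{A'}(u)$ is $\psi(y) - \psi(y')$.

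Integrating first over fibers, we find
\[
\langle A, A' \rangle_{w_j} = 2^{-\chi(U)/2} \int_{u \in S} \Psi_A(u) \overline{\Psi_{A'}(u)}, \qquad \Psi_A(u) = 2^{\chi(W_A)/2} \int_{y \in \cF_A(u)} e(\psi(y)).
\]
This form is Hermitian and positive semidefinite.
\end{proof}

Next we identify the sign of $G$ with the surgery obstruction.

\begin{lem} \label{Sign}
Let $M''$ and $W$ be as in Lemma \ref{Surgery}. Then either $G(W) > 0$ and $M'' \cong_X M$, or $G(W) < 0$ and $M'' \# \Sigma_K \cong_X M$.
\end{lem}
\begin{proof}
Take $E$ as in Lemma \ref{Surgery}, so that $E$ is a disk or $E_K$. An $h$-cobordism starting at $(M,f_0)$ is diffeomorphic to $(M,f_0) \times [0,1]$, up to homotopy of the structure. On this cylinder $\varphi = 0$, so its value under $G$ is positive. By Lemma \ref{GaussProperties}, $G(W \natural E) > 0$.

If $E$ is a disk, this is the first alternative. If $E = E_K$, the quadratic function of $W \natural E$ is the orthogonal sum of those of $W$ and $E_K$. The latter has Arf invariant one, so its Gauss sum is negative. Hence $G(W) < 0$, which is the second alternative.
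\end{proof}

\begin{prop} \label{Kervaire}
If $n \equiv 1 \bmod 4$, then $M' \cong_X M$.
\end{prop}
\begin{proof}
Suppose not. By Proposition \ref{UpTobP} we have $M' \cong_X M \# \Sigma_K$, and so $M \# \Sigma_K \not\cong_X M$. Lemma \ref{Sign} then gives the following two facts.
\begin{itemize}
\item[(a)] Every $B$-bordism from $(M,f_0)$ to $M$, with any structure, has $G > 0$.
\item[(b)] Every $B$-bordism from $(M,f_0)$ to $M'$, with any structure, has $G < 0$.
\end{itemize}

Let $N$ be a closed $B$-manifold of dimension $n+1$. Applying (a) to $(M \times [0,1]) \sqcup N$ shows that $G(N) = 1$. By part 3 of Lemma \ref{Approximation}, there is $j \geq j_0$ such that $G = 1$ on closed $B_j$-manifolds. Choose $j' \geq j$ as in part 4 of that lemma, for both $M$ and $M'$. By Proposition \ref{GaussPositive}, equation \eqref{Key} holds for the structure $B_{j'}$, the invariant $w_{j'}$ and $T = (M,f_0)$.

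Consider a nonzero term on either side of that equation. It comes from a $B_{j'}$-structure $f$ on $M''$, where $M''$ is $M$ or $M'$, together with a $B_{j'}$-bordism $W'$ from $(M,f_0)$ to $(M'',f)$. The integrand equals $G(W')$. The $B_j$-structure induced by $f$ comes from a $B$-structure. As $\Omega_n(B) \to \Omega_n(B_j)$ is injective, this $B$-structure is joined to $(M,f_0)$ by a $B$-bordism $W$. As $B_j$-manifolds, $W$ and $W'$ have the same boundary. Since $w_j$ is well defined, $G(W') = G(W)$.

By (a), every term on the left of \eqref{Key} is therefore nonnegative, and the term $f = f_0$ is strictly positive. By (b), every term on the right is nonpositive. This is a contradiction.
\end{proof}

\subsection{The reconstruction theorem} \label{Conclusion}

\begin{thm} \label{Main}
Let $n \geq 5$, let $X$ be simply connected of finite type, and let $M$ and $M'$ be closed simply connected $n$-dimensional $X$-manifolds with $\pi_i(X,M)$ finite for $i \leq n$. Then all unitary field theories over $X$ agree on $M$ and $M'$ if and only if $M' \# \Sigma \cong_X M$ for some $\Sigma \in \Theta_n^0$. In that case all field theories over $X$, with any ground field, agree on $M$ and $M'$.
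\end{thm}
\begin{proof}
If the unitary theories agree, the conclusion is Proposition \ref{UpTobP} for $n \not\equiv 1 \bmod 4$ and Proposition \ref{Kervaire} for $n \equiv 1 \bmod 4$.

For the converse we may assume $n \equiv 3 \bmod 4$. By \cite[Theorem 1]{GRW}, every oriented TQFT $Z_0$ valued in vector spaces over a field satisfies $Z_0(A \# \Sigma) = Z_0(A)$, for each nonempty bordism $A$ and each $\Sigma \in bP_{n+1}$. Given a theory $Z$ over $X$, let $Z_0$ be its restriction to manifolds mapped to the base point. After a homotopy, a disk $D \subset M'$ maps to the base point. Then $Z(D \# \Sigma) = Z(D)$. Gluing on the complement of $D$ gives $Z(M' \# \Sigma) = Z(M')$.
\end{proof}

\begin{cor}[Detection of exotic spheres]
For each $n \geq 5$ there is a unitary oriented $n$-dimensional TQFT $Z$ such that, for homotopy spheres $\Sigma$ and $\Sigma'$,
\[
Z(\Sigma) = Z(\Sigma') \iff \Sigma - \Sigma' \in \Theta_n^0.
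\]
For $n \not\equiv 3 \bmod 4$, this one theory distinguishes all homotopy $n$-spheres.
\end{cor}
\begin{proof}
The group $\Theta_n$ is finite \cite{KM}. By Theorem \ref{Main} with $X$ a point, finitely many unitary theories $Z_1, \dots, Z_r$ separate the cosets of $\Theta_n^0$, and every theory is constant on these cosets. On connected manifolds, the direct sum containing $a_i$ copies of $Z_i$ has partition function $\sum a_i Z_i$. Choose the vector of positive integers $(a_i)$ outside the finitely many hyperplanes on which two cosets receive the same value.
\end{proof}

\appendix

\section{Calculations for manifolds}

\subsection{The tower $B_j$} \label{TowerAppendix}

A tower of abelian groups is \emph{pro-zero} if each term receives the zero map from some later term. Pro-zero towers are closed under subobjects, quotients and extensions. Consequently, if the $E^2$-terms of a tower of first quadrant spectral sequences are pro-zero in each bidegree, then so is the abutment in each degree.

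\begin{proof}[Proof of Lemma \ref{Approximation}]
Fix a prime $p$. Multiplication by $k$ on $Q$ acts on the connected Hopf algebra $H_*(Q; \bbF_p)$ as the $k$th convolution power of the identity. Write the identity as $1 + N$, where $1$ is the convolution unit. Since $N$ vanishes in degree zero, its $r$th convolution power vanishes in degrees below $r$. We also have $(1+N)^{p^m} = 1 + N^{p^m}$. So multiplication by any multiple of $p^m$ kills reduced homology in degrees below $p^m$.

The relative Serre spectral sequence of $B \to B_j \to Q$ has the form
\[
\widetilde H_a(Q; \bbF_p) \otimes H_b(B; \bbF_p) \Longrightarrow H_{a+b}(B_j, B; \bbF_p).
\]
By the previous paragraph its $E^2$-terms are pro-zero. Hence $H_i(B_j, B; \bbF_p)$ is pro-zero for every $i$ and $p$. Dually, each class in $H^i(B_1, B; \bbF_2)$ dies in some $H^i(B_j, B; \bbF_2)$. This proves part 1.

Let $C_j$ be the cofiber of $MB \to MB_j$. By the Thom isomorphism and induction on the order of the coefficient group, the homology of $C_j$ with any finite coefficients is pro-zero. The mod $m$ Moore spectrum has finite homotopy groups. So the Atiyah-Hirzebruch spectral sequence shows that $\pi_{n+1}(C_j; \bbZ/m)$ is pro-zero. This group naturally contains $R_j/mR_j$, where $R_j = \pi_{n+1}(C_j)$. We conclude that
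\begin{equation} \label{Divisible}
\text{for all } j \text{ and } m, \text{ the image of } R_{j'} \to R_j \text{ lies in } mR_j \text{ for large } j'.
\end{equation}
We apply this to the exact sequence
\[
\Omega_{n+1}(B) \to \Omega_{n+1}(B_j) \to R_j \to \Omega_n(B) \to \Omega_n(B_j).
\]

Let $N_j$ be the kernel of the last map. These groups decrease with $j$, and we claim that $N_1$ is finite. It is finitely generated, so it suffices to show that $H_n(B; \bbQ) \to H_n(P \times \BSO; \bbQ)$ is injective. By the Serre exact sequence of $\BSO\langle n \rangle \to B \to P$, an element of the kernel comes from $H_n(\BSO\langle n \rangle; \bbQ) = \pi_n(\BSO) \otimes \bbQ$. This group injects into $H_n(\BSO; \bbQ)$, because $\BSO$ is an $H$-space. The claim follows.

Now $N_j$ is the image of $R_j$. Taking $m = |N_1|$ in \eqref{Divisible} gives $N_j \subset mN_1 = 0$ for large $j$. This proves part 2.

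For such $j$, the group $R_j$ is the cokernel of $\Omega_{n+1}(B) \to \Omega_{n+1}(B_j)$. A homomorphism as in part 3 therefore factors through $R_j/mR_j$ for some $m$, and part 3 follows from \eqref{Divisible}.

For part 4, note that the map $T \to X$ has finitely many homotopy classes of lifts to $P$. So the composites $T \to P \times \BSO \xrightarrow{d} Q$ arising from structures on $T$ form a finite subset $D$ of the finitely generated abelian group $[T,Q]$. Take $j'$ so large that no nonzero element of $D$ is divisible by $j'!$, and that $j'!/j!$ kills the torsion subgroup of $[T,Q]$.

A $B_{j'}$-structure on $T$ gives $z \in [T,Q]$ with $j'!\,z \in D$. Thus $j'!\,z = 0$, and $z$ is torsion. For the induced $B_j$-structure, the composite $T \to B_j \to Q$ is $(j'!/j!)\,z = 0$. So this structure lifts to the fiber $B$.
\end{proof}

\subsection{The Gauss sum} \label{GaussAppendix}

\begin{proof}[Proof of Lemma \ref{GaussProperties}]
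Multiplicativity is immediate from the definition.

Put $T = \partial W$ and $H = H^\mu(W,T)$. By Lefschetz duality, the radical of the intersection form on $H$ is $\Rad = \delta H^{\mu-1}(T)$. The function $\varphi$ is additive on $\Rad$. The sum $\gamma = \sum_{y \in H} e(\varphi(y))$ satisfies
\[
|\gamma|^2 = \sum_{x,y \in H} e\big(\varphi(x+y) - \varphi(y)\big) = |H| \sum_{x \in \Rad} e(\varphi(x)).
\]
So $\gamma = 0$ unless $\varphi$ vanishes on $\Rad$, and in that case $|\gamma|^2 = |H|\,|{\Rad}|$. The latter case holds when $W$ is closed. As $\gamma$ is then a Gaussian integer whose norm is a power of two, its phase is an eighth root of unity.

To find the modulus of $G(W)$ when $\gamma \neq 0$, put
\[
s = \sum_{i < \mu} (-1)^i \dim H^i(W,T), \qquad s' = \sum_{i < \mu} (-1)^i \dim H^i(W).
\]
We use three identities, each depending on the fact that $\mu$ is odd.
\begin{itemize}
\item Lefschetz duality gives $\chi(W) = s + s' - \dim H$.
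\item The exact sequence of the pair, cut off at $H^{\mu-1}(T) \to \Rad \to 0$, gives $\dim \Rad = s - s' + \kappa(T)$.
\item The $i$th homotopy group of $\Map_*(W/T, K)$ is $H^{\mu-i}(W,T)$, so each component has weight $2^{-s}$.
\end{itemize}
Therefore
\[
\log_2 |G(W)| = \tfrac12 \chi(W) - s + \tfrac12 (\dim H + \dim \Rad) = \tfrac12 \kappa(T).
\]

It remains to prove bordism invariance. Let $V$ be a $B_{j_0}$-manifold with $\partial V = W \cup_T -W'$. On
\[
H^\mu(\partial V, T) = H^\mu(W,T) \oplus H^\mu(W',T)
\]
consider the quadratic function $q(y,y') = \varphi(y) - \varphi(y')$. It vanishes on the image $L$ of $H^\mu(V,T)$, because $h$ is defined on a bordism group. For $a \in H^{\mu-1}(T)$, the pair $(\delta a, \delta a)$ lies in $L$. So $\varphi$ vanishes on the radical for $W$ exactly when it does for $W'$. If it does not, then $G(W) = G(W') = 0$.

Otherwise $q$ descends to the nondegenerate quotient $\overline H$ of $H^\mu(\partial V, T)$. Let $F$ be the kernel of $H^\mu(\partial V) \to H^\mu(T)$, which is the image of $H^\mu(\partial V, T)$. Its orthogonal complement $F^\perp$ is the image of the Gysin map from $H^{\mu-1}(T)$. This lies in $F$, because $T$ has trivial normal bundle in $\partial V$. Hence $\overline H = F/F^\perp$.

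The image $\Lambda$ of $H^\mu(V)$ in $H^\mu(\partial V)$ satisfies $\Lambda = \Lambda^\perp$, by duality. The image of $L$ in $F$ is $\Lambda \cap F$, since a class on $V$ which vanishes on $T$ lifts to $H^\mu(V,T)$. We have
\[
(\Lambda \cap F)^\perp \cap F = (\Lambda + F^\perp) \cap F = (\Lambda \cap F) + F^\perp.
\]
So the image $\overline L$ of $L$ in $\overline H$ is its own orthogonal complement, and $q$ vanishes on it. Summing over cosets of $\overline L$ shows that the Gauss sum of $q$ on $\overline H$ equals $|\overline L| > 0$. Thus $G(W)$ and $G(W')$ have the same phase. They have the same modulus by the first part of the proof.
\end{proof}

\end{document}
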